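# A ladder expansion for percolation: mean-field behavior in dimension eight and above

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nearest-neighbor Bernoulli bond percolation on $\mathbb Z^d$ has mean-field critical behavior for every $d\ge 8$. The infrared bound and the triangle condition hold, and the critical two-point function is asymptotic to $A|x|^{2-d}$. This was previously established for $d\ge 11$, with computer assistance. Among the dimensions where it is predicted, only $d=7$ remains. The proof rests on an exact expansion of the two-point function whose terms are ladders of self-avoiding polygons. Its numerical part is short enough to be checked by hand.

## 1 Introduction

### 1.1 Motivation and main results

Declare each nearest-neighbor edge of $\mathbb Z^d$ open with probability $p$, independently of the others. Let $\tau_p(x)=\mathbb P_p(0\leftrightarrow x)$ and $\chi(p)=\sum_x\tau_p(x)$, and let $p_c$ be the critical probability. For $d>6$ the critical exponents are predicted to be those of a tree. Aizenman and Newman [1] and Barsky and Aizenman [2] derived several of them from the triangle condition $\tau_{p_c}*\tau_{p_c}*\tau_{p_c}(0)<\infty$. Most later work starts from the stronger property
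$$\tau_{p_c}(x)\sim A|x|^{2-d}\quad\text{as }x\to\infty,\text{ for some }A>0.\tag{A}$$

Hara and Slade [14] adapted the lace expansion of Brydges and Spencer [6] to percolation. They obtained the triangle condition for sufficiently spread-out models with $d>6$, and for the nearest-neighbor model with $d\ge19$ [16]. Property (A) was proved in these two settings in [13] and [12]. Fitzner and van der Hofstad [8] reached $d\ge11$ with a non-backtracking expansion and extensive computer calculations. The alternative approach of [7] also needs a small parameter.

Recently, Blanc-Renaudie [4] showed that for $d>6$ property (A), if true, can be certified by a finite computation. That computation has not been carried out, and the dimensions $7\le d\le10$ are left open there. We settle three of these four dimensions.

**Theorem 1.1.** *Property (A) holds for nearest-neighbor bond percolation on $\mathbb Z^d$ for every $d\ge8$.*

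The main step is an explicit infrared bound. Let $\varphi(k)=\frac1d\sum_{i=1}^d\cos k_i$.

**Theorem 1.2.** *Let $d\ge8$. Then $2dp_c\le1.105$, and for every $p\in[0.99/(2d),p_c)$ and every $k\ne0$ in $[-\pi,\pi]^d$,*
$$0<\hat\tau_p(k)\le\frac65\cdot\frac1{2dp\,(1-\varphi(k))}.$$
*In particular the triangle condition holds.*

By [1, 2] and the one-arm theorem of Kozma and Nachmias [18], we obtain the usual exponents.

**Corollary 1.3.** *Let $d\ge8$, and let $\mathcal C(0)$ be the cluster of the origin. Then $\chi(p_c-\varepsilon)\asymp\varepsilon^{-1}$ and $\mathbb P_{p_c+\varepsilon}(|\mathcal C(0)|=\infty)\asymp\varepsilon$ as $\varepsilon\downarrow0$. Moreover $\mathbb P_{p_c}(|\mathcal C(0)|\ge n)\asymp n^{-1/2}$ and $\mathbb P_{p_c}(0\leftrightarrow\partial[-n,n]^d)\asymp n^{-2}$ as $n\to\infty$.*

Other results proved under (A) also become unconditional. These include the sharp subcritical asymptotics of [4] and the super-Brownian limits of [5] for $d\ge8$, and the supercritical exponents of [10] for $d\ge9$.

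**Other notations.** Let $\Omega=2d$, $\alpha=\Omega p$, $D(x)=\mathbf 1_{|x|=1}$ and $\delta(x)=\mathbf 1_{x=0}$. Here $|x|$ is the Euclidean norm, and $\langle x\rangle=\max(1,|x|)$. A function is *symmetric* if it is invariant under permutations and sign changes of the coordinates. We write $\sigma_a$ for the uniform probability on the orbit of $a$ under these maps.

Let $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$, let $\int$ denote the normalized integral over $[-\pi,\pi]^d$, and let $\mathsf C=1/(1-\varphi)$. The number of $n$-step non-backtracking walks from $0$ to $x$ is $b_n(x)$. A *polygon* is a closed path that repeats no vertex except its starting point. We count an edge traversed twice as a polygon of length two.

### 1.2 About the proofs

We want to know how much the two-point function drops when a set $A$ is forbidden. To find out, we explore the cluster off $A$, and then explore one at a time the clusters of the vertices where it enters $A$. This expresses the drop exactly through two-point functions with new forbidden sets.

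In Section 2 we iterate this identity. The term of order $N$ is bounded by a ladder of $N$ polygons. Each additional polygon costs a single open triangle, whose three lines avoid one another. A reflection symmetry makes the displacements of different polygons orthogonal. The second moment of a ladder therefore carries a factor $N$ instead of $N^2$. These two features make the expansion usable when $d=8$.

Section 3 bounds the few random walk integrals that we need. Section 4 estimates the diagrams by Fourier analysis and proves Theorem 1.2 by continuity in $p$. Section 5 deduces Theorem 1.1 and needs no further numerical estimate.

### 1.3 Further remarks

**Comparison with earlier work.** Our expansion is a lace expansion, but unlike those of [14, 8] it does not use pivotal edges. We have not found it in the literature. Revealing clusters successively off one another is Aizenman's off method, in the iterated form used in [4, Section 2.2].

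The continuity argument is standard [14]. Diagrams with mutually avoiding lines, the extraction of short paths, and symmetrized random walk integrals come from [15, 8]. Related methods give $d\ge9$ on the body-centered cubic lattice [11]. Section 5 follows Hara's scheme [12] of improving the decay of $\tau$ and of the expansion coefficients in turn. It also borrows the use of $L^q$ norms from [19].

**Dimension seven.** We do not prove anything for $d=7$. The expansion is valid there, but the integral $\int\varphi^2\mathsf C^3$ is about twice as large as for $d=8$, and the estimates of Section 4 do not close.

**Numerical computations.** All numerical input comes from the rational recursion (3.2), run for 40 steps with $d=8$ and for 20 steps with $d=9$. The second case covers all $d\ge9$, so we do not rely on [8].

### 1.4 Table of notation

| Symbol | Explanation | Location |
|---|---|---|
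| $\Pi_N$ | Expansion coefficient of order $N$ | Section 2.2 |
| $T_{\rm f},T_{\rm l},r$ | Bounds for the first, last and intermediate polygons | (2.1) |
| $W_{\rm f},W_{\rm l},W_{\rm m},W_1$ | Diagrams weighted by a squared displacement | (2.2) |
| $W_{\rm odd},W_{\rm even}$ | Bounds for the second moments of the coefficients | (2.3) |
| $u_n,H_{j,m}$ | Return probabilities and random walk integrals | Section 3 |

## 2 Diagrammatic bounds

### 2.1 Main results

We attach the following quantities to a parameter $p$ and a symmetric function $G\ge0$ with $\sum_x\langle x\rangle^2G(x)<\infty$. Let $g=pD*G$, and
$$\ell=\Omega(\Omega-2)p^4,\qquad X_m=\|p^6b_6*G^{*m}\|_\infty,\qquad S=\max_{\|a\|_1\ge2}\sum_{n\le5}\tbinom{n+1}2b_n(a)p^n.$$
The unweighted diagrams are
$$\begin{aligned}
T_{\rm f}&=\Omega p^2+\tfrac92\ell+7X_1+\tfrac52X_2+\tfrac12X_3, &\Lambda&=\tfrac52\ell+3X_1+\tfrac12X_2,\\
T_{\rm l}&=\Omega p^2+6\ell+10X_1+4X_2+X_3, &B&=\max_{a\ne0}\,g*G(a),\\
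r&=\max\big(T_{\rm l}/\alpha,\ S+15X_1+5X_2+X_3\big).
\end{aligned}\tag{2.1}$$
For a function $f$, let $W[f](y)=\sum_{x'-x=y}\big|\frac{x+x'}2\big|^2f(x)f(x')$. The weighted diagrams are
$$\begin{aligned}
W_{\rm f}&=\tfrac12\max_{a\ne0}W[g](a),\qquad W_{\rm l}=\max_{a\ne0}W[G](a),\qquad W_{\rm m}=\max_{a,b\ne0}\sigma_a*\sigma_b*W[G](0),\\
W_1&=2\ell+3X_1+2\Omega p^2\big((12d-20)p^4+X_1\big)+\tfrac12\sum_x|x|^2(p^3b_3*G)(x)^2.
\end{aligned}\tag{2.2}$$
Finally let $U=W_{\rm f}T_{\rm l}+T_{\rm f}W_{\rm l}+(\frac12\Omega p^2+W_1)B$ and $V=T_{\rm f}W_{\rm m}T_{\rm l}$. When $r<1$, let
$$W_{\rm odd}=W_1+\frac{rU}{1-r^2}+\frac{(1+r^2)V}{(1-r^2)^2},\qquad W_{\rm even}=\frac U{1-r^2}+\frac{2rV}{(1-r^2)^2}.\tag{2.3}$$
All these quantities are increasing in $G$. In this section $p<p_c$ and $G=\tau=\tau_p$, which decays exponentially [9].

**Theorem 2.1.** *If $r<1$, there are symmetric summable functions $\Pi_{\rm odd},\Pi_{\rm even}\ge0$ such that*
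$$1/\hat\tau=1-\alpha\varphi+\hat\Pi_{\rm odd}-\hat\Pi_{\rm even},\qquad\sum_x|x|^2\Pi_{\rm odd}(x)\le W_{\rm odd},\qquad\sum_x|x|^2\Pi_{\rm even}(x)\le W_{\rm even}.$$

**Theorem 2.2.** *We have $(\Omega-1)p\le1+\Lambda$.*

### 2.2 The expansion

For $A\subset\mathbb Z^d$, let $\tau^A(v,x)$ be the probability that some open path joins $v$ to $x$ without visiting $A$.

Fix $v\notin A$, and let $\mathcal K$ be the cluster of $v$ in $\mathbb Z^d\setminus A$. An *entry* is a vertex of $A$ joined to $\mathcal K$ by an open edge. Order the entries using independent uniform labels on the vertices. For an entry $w$, let $A'(w)$ be the union of $\mathcal K$ and of the clusters in $\mathbb Z^d\setminus\mathcal K$ of the entries preceding $w$. We call $w$ a *gate* if $w\notin A'(w)$.

**Lemma 2.3.** *For $v\notin A$,*
$$\tau(x-v)=\tau^A(v,x)+\sum_w\mathbb E\big[\mathbf 1(w\text{ is a gate})\,\tau^{A'(w)}(w,x)\big].$$
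*The same identity holds in the lattice with one edge deleted.*

*Proof.* An open path from $v$ that ends outside $\mathcal K$ leaves $\mathcal K$ for the last time through an entry. Hence the cluster of $v$ is the disjoint union of $\mathcal K$ and, over all gates $w$, of the cluster of $w$ in $\mathbb Z^d\setminus A'(w)$. For a fixed set $A'$, the event that $w$ is a gate with $A'(w)=A'$ depends only on the labels and on the edges touching $A'$. It is thus independent of the configuration in $\mathbb Z^d\setminus A'$. Summing over $A'$ gives the result. ∎

Take independent configurations $\omega_0,\omega_1,\dots$, each with its own labels. Let $w_{-1}=0$ and $A_{-1}=\mathbb Z^d\setminus\{0\}$. We call $(w_0,\dots,w_N)$ a *chain* if each $w_j$ is a gate in $\omega_j$ for the pair $(w_{j-1},A_{j-1})$, where inductively $A_j=A'(w_j)$. Let $\pi_N(x)$ be the expected number of chains with $w_N=x$. This is a symmetric function.

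Since $\tau^{A_{-1}}(0,\cdot)=\delta$, iterating Lemma 2.3 gives
$$\tau=\delta+\sum_{n=0}^{N-1}(-1)^n\pi_n*\tau+(-1)^NR_N,\qquad0\le R_N\le\pi_N*\tau.\tag{2.4}$$
The entries at step $0$ are the neighbors joined to $0$ by an open edge, so $\pi_0\le pD$. We put
$$\Pi_1=\pi_1+pD-\pi_0,\qquad\Pi_N=\pi_N\quad(N\ge2).$$
Let $\Pi_{\rm odd}$ and $\Pi_{\rm even}$ be the sums of the $\Pi_N$ over odd $N\ge1$ and even $N\ge2$ respectively.

### 2.3 Sums over polygons

We need the BK inequality [3] in a form that retains constraints between the paths.

**Lemma 2.4.** *Let $\mathcal W$ be a family of $n$-tuples of pairwise edge-disjoint finite paths. Let $\omega,\omega_1',\dots,\omega_n'$ be independent configurations. Then*
$$\mathbb P(\exists(\eta_i)\in\mathcal W:\ \eta_i\subset\omega\ \ \forall i)\le\mathbb P(\exists(\eta_i)\in\mathcal W:\ \eta_i\subset\omega_i'\ \ \forall i).$$

*Proof.* We may assume that $\mathcal W$ is finite. Replace the edges one at a time by $n$ independent copies, and condition on all other variables. Suppose that the event depends on the edge before its replacement. Its conditional probability is then $p$. Some tuple needs this edge in exactly one of its paths, and needs nothing else. So the conditional probability is at least $p$ after the replacement. ∎

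For points $x_0,\dots,x_n$, let $[x_0,\dots,x_n]$ be the probability of the following event. There are paths from $x_{i-1}$ to $x_i$, open in $\omega_i'$, whose concatenation is self-avoiding if $x_0\ne x_n$ and is a polygon if $x_0=x_n$. Paths of length zero are allowed. We write $x{\sim}y$ in place of $x,y$ when that piece must be a single edge. These probabilities are invariant under lattice automorphisms and under reversal of the list.

For $z\ne0$, define
$$K(z,w)=\tfrac12\sum_{v\ne v'}[0{\sim}v,z,w,v'{\sim}0]\quad(w\ne0),\qquad K(z,0)=\sum_v[0{\sim}v,z,0].$$
Let $K_0$ be the sum over neighbors $v$ of $0$ of $p$ times the probability that $v\leftrightarrow0$ without the edge $\{0,v\}$.

**Lemma 2.5.** *The following bounds hold.*

(a) $\sum_{z\ne0,\,w\ne z}K(z,w)\le T_{\rm f}$.

(b) $\sum_{w\ne0,\,x\ne w}[0,w,x,0]\le T_{\rm l}$.

(c) *For $a\ne0$,* $\sum_{z\ne w}[a,z,w,0]\le r$.

(d) $K_0+\sum_{w\ne0}K(w,w)\le\Lambda$.

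(e) $\sum_w|w|^2K(w,w)\le W_1$ *and* $\sum_z|z|^2K(z,0)\le\Omega p^2+2W_1$.

*Proof.* Each of (a)–(d) is a sum over marked points on a path or polygon. Let $\nu(n)$ be the number of ways to place the marks on an object of length $n$, counted with the factor $\frac12$ where it occurs. Objects of length less than six are handled by a union bound. The oriented polygons rooted at $0$ have total weight $\Omega p^2$ in length two and $\ell$ in length four.

For longer objects, take a union bound over the first six steps and the marks among them. If a polygon has two prescribed edges $v'0$ and $0v$, we start at $v'$. By the BK inequality each remaining piece is bounded by $\tau$, or by $\tau-\delta$ if it must have positive length.

The result is $p^6b_6*\Theta(\tau)$, evaluated at the endpoint, for some convolution polynomial $\Theta$. Substituting $(1-t)^{-1}$ for $\tau$ counts the placements of the marks on a line. Therefore $\Theta((1-t)^{-1})=\sum_{n\ge6}\nu(n)t^{n-6}$, which determines $\Theta$:

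| Sum | $\nu(n)$ | $\Theta(y)$ |
|---|---|---|
| (a) | $\frac12\binom{n-1}2+n-1$ | $7y+\frac52y^2+\frac12y^3$ |
| (b) | $\binom n2$ | $10y+4y^2+y^3$ |
| (c) | $\binom{n+1}2$ | $15y+5y^2+y^3$ |
| (d), with $n\ge4$ | $\frac12(n+1)$ | $3y+\frac12y^2$ |

This proves (a), (b), (d), and (c) when $\|a\|_1\ge2$. When $|a|=1$, close the path with the edge $0a$, give this edge weight $p$, and sum over $a$. This produces polygons with $\nu(n)=\binom n2$. So $\alpha$ times the sum in (c) is at most $T_{\rm l}$.

For (e) and for later use, note that $\hat b_4=\hat D^4-(3\Omega-2)\hat D^2+\Omega(\Omega-1)$. Hence
$$b_4(e_1+e_2)=12d-20,\qquad b_4(2e_1)=6d-6.\tag{2.5}$$
We split $2\sum_w|w|^2K(w,w)$ according to the lengths of the two sides of the polygon between $0$ and $w$. These lengths have the same parity.

- If one side has length one, then $|w|=1$. The contribution is at most $2(\ell+X_1)$.
- If both have length two, then $|w|^2=2$. The contribution is at most $2\ell$.
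- If one has length two and the other at least four, then $|w|^2=2$, except that $|w|^2=4$ when the short side is straight. The contribution is at most $2\big(2X_1+2\Omega p^2((12d-20)p^4+X_1)\big)$.
- If both have length at least three, the contribution is at most $\sum_w|w|^2(p^3b_3*\tau)(w)^2$.

The total is at most $2W_1$. In $K(z,0)$, the polygons of length two contribute $\Omega p^2$. For the others, a union bound over the last edge gives $2K(z,z)$. ∎

### 2.4 Ladders: proof of Theorem 2.1

**From chains to ladders.** Consider a chain $(w_0,\dots,w_N)$. For each $j$ there is a self-avoiding $\omega_j$-open path $\gamma_j$ from $w_{j-1}$ to $w_j$. All its vertices except $w_j$ lie in $A_j\setminus A_{j-1}$.

For $j<N$ we have $w_{j+1}\in A_j$, and $A_j$ is connected in $\omega_j$. So some vertex $z_j$ of $\gamma_j$ is joined to $w_{j+1}$ by a self-avoiding $\omega_j$-open path $\beta_{j+1}\subset A_j$ that meets $\gamma_j$ only at $z_j$. Since $w_j\notin A_j$, we have $z_j\ne w_j$.

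Call the part of $\gamma_j$ from $z_j$ to $w_j$ the $j$-th *rung*. We have $z_0=0$, and we set $z_N=w_N$. The $j$-th *cell* has two *rails*: the path $\beta_j$ from $z_{j-1}$ to $w_j$, and the part of $\gamma_j$ from $w_{j-1}$ to $z_j$. For $N=3$ the picture is:

```
z0 = 0 ------ w1 ------ z2 ------ w3 = z3
  |           |         |        /
  w0 -------- z1 ------ w2 -----'
```

Each cell forms a polygon together with its adjacent rungs. Indeed, $\beta_j$ and rung $j-1$ lie in $A_{j-1}$ apart from $w_{j-1}$, while $\gamma_j$ avoids $A_{j-1}$ apart from $w_j$.

If $w_1\ne0$, then $\beta_1$ starts with an edge $0v'$ such that $v'$ precedes $w_0$. For given $v'$ and $w_0$ this has probability $\frac12$, independently of the configurations. Likewise, a neighbor that is an entry but not a gate at step $0$ closes a polygon through an earlier neighbor. By Lemma 2.4,
$$\Pi_1(0)\le\Omega p^2+K_0,\qquad\Pi_1(w)\le K(w,w)\quad(w\ne0).$$
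So $\Pi_1$ is summable, and its second moment is at most $W_1$.

Now let $N\ge2$ and fix $(z_j,w_j)_{1\le j\le N}$. Apply Lemma 2.4 to each $\omega_j$ in turn, which puts all rails and rungs in independent configurations. Then choose $h\in\{1,\dots,N\}$. Group rung $j$ with cell $j$ if $j<h$, and with cell $j+1$ if $j\ge h$. Rung $0$ always stays with cell $1$. Discard the constraints between different groups.

This bounds the weight of the ladder by a product $P_h$ with one factor per cell:

- for $j<h$, the factor is $K(z_1,w_1)$ if $j=1$, and $[w_{j-1},z_j,w_j,z_{j-1}]$ otherwise;
- for $j>h$, it is $[z_j,w_{j-1},z_{j-1},w_j]$;
- for $j=h\ge2$, it is $\tau(z_j-w_{j-1})\tau(w_j-z_{j-1})$;
- for $j=h=1$, it is $\frac12g(z_1)g(w_1)$ if $w_1\ne0$, and $g(z_1)$ if $w_1=0$.

With $P=\min_hP_h$ we obtain $\Pi_N(x)\le\sum P$. The sum runs over the points with $w_N=x$, $z_1\ne0$, $w_N\ne w_{N-1}$, and $z_j\ne w_j$ for $j<N$. Using $P_N$ and Lemma 2.5, we get $\|\Pi_N\|_1\le T_{\rm f}r^{N-2}B$. So we may let $N\to\infty$ in (2.4), which gives the formula for $1/\hat\tau$.

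**Orthogonality.** For $j\ge1$, let $a_j=w_j-z_j$ and $m_j=(w_j+z_j)/2$. Let $m_0=0$ and $\mu_j=m_j-m_{j-1}$, so that $w_N=\sum_j\mu_j$. We call cell $1$ *degenerate* if $w_1=0$, and cell $N$ *degenerate* if $w_N=z_{N-1}$. No other cell is degenerate.

Suppose that cell $j$ is not degenerate. Change $\mu_j$ into $-\mu_j$, keeping all the $a_i$ and the other $\mu_i$ fixed. The other cells are only translated. The marked points of cell $j$ undergo a translation, a point reflection and a reversal of their order. Hence every $P_h$ is preserved, and so is $P$. The range of summation is preserved too.

Therefore $\sum\mu_i\cdot\mu_j\,P=0$ for $i\ne j$, apart from the terms where both cells are degenerate. For those terms we use $2\mu_1\cdot\mu_N\le|\mu_1|^2+|\mu_N|^2$. Thus
$$\sum_x|x|^2\Pi_N(x)\le\sum_{j=1}^N\sum c_j|\mu_j|^2P,$$
where $c_j=2$ if cell $j$ is degenerate and $c_j=1$ otherwise. The bounds below show that all these sums converge absolutely.

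**Summing the cells.** We bound the $j$-th term using Lemma 2.5.

- *Last cell.* Use $P_N$. The first $N-1$ cells have total weight at most $T_{\rm f}r^{N-2}$. The last gives at most $W[\tau](a_{N-1})$. Indeed, the excluded term $w_N=w_{N-1}$ of $W[\tau]$ equals the degenerate term, and so absorbs the factor $c_N=2$. The total is at most $T_{\rm f}r^{N-2}W_{\rm l}$.
- *Intermediate cell $j$.* Use $P_j$. The cells on the left sum to a symmetric function of $a_{j-1}\ne0$, of mass at most $T_{\rm f}r^{j-2}$. Those on the right sum to a symmetric function of $a_j\ne0$, of mass at most $T_{\rm l}r^{N-j-1}$. Cell $j$ gives $W[\tau](a_{j-1}+a_j)$. The total is at most $Vr^{N-3}$.
- *First cell, not degenerate.* Use $P_1$. The total is at most $W_{\rm f}r^{N-2}T_{\rm l}$.
- *First cell, degenerate.* Here $c_1|\mu_1|^2=|z_1|^2/2$. Use $P_N$, Lemma 2.5(e) and $\tau-\delta\le g$. The total is at most $(\frac12\Omega p^2+W_1)r^{N-2}B$.

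Altogether $\sum_x|x|^2\Pi_N(x)\le Ur^{N-2}+(N-2)Vr^{N-3}$. Summing over odd and even $N$ gives (2.3). ∎

### 2.5 Upper bound on $p$: proof of Theorem 2.2

Let $\chi'$ be the expected size of the cluster of a vertex when one of its incident edges is deleted. Clearly $\chi\le(1+p)\chi'$. By Lemma 2.3 applied to $(0,A_{-1})$,
$$\chi=1+\sum_v\mathbb E\big[\mathbf 1(v\text{ is a gate})\,\|\tau^{A'(v)}(v,\cdot)\|_1\big].$$
Expand $\tau^{A'(v)}(v,\cdot)$ by Lemma 2.3 in the lattice without the edge $\{0,v\}$. The leading term has mass $\chi'$. Each gate $w$ subtracts a term of mass at most $\chi'$, because $A'(w)$ contains a neighbor of $w$.

Every such gate closes a polygon of length at least four. So does every entry at step $0$ that is not a gate. As in Section 2.4, their expected number is at most $K_0+\sum_{w\ne0}K(w,w)\le\Lambda$. Hence $\chi\ge1+(\alpha-\Lambda)\chi'$, and so $\alpha-\Lambda\le1+p$. ∎

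**Remark 2.6.** To leading order for large $d$, $\|\Pi_1\|_1\approx\Omega p^2+\frac52\ell$ and $\|\Pi_2\|_1\approx\Omega p^3$. This agrees with the expansion $\Omega p_c=1+\Omega^{-1}+\frac72\Omega^{-2}+\cdots$ of [17].

## 3 Random walk integrals

Let $H_{j,m}=\int\varphi^j\mathsf C^m$. We use two polynomials in $\varphi$. For $d=8$, they are
$$q_3=\frac{\hat b_3}{16^3}=\varphi^3-\tfrac{31}{256}\varphi,\qquad q_6=\frac{\hat b_6+5500}{16^6}=\frac{\hat D^6-76\hat D^4+1395\hat D^2+1900}{16^6}.$$
These formulas follow from $\hat b_2=\hat D^2-16$ and $\hat b_{n+1}=\hat D\hat b_n-15\hat b_{n-1}$ for $n\ge2$. We have $q_6\ge0$, because the minimum of $y^3-76y^2+1395y+1900$ on $y\ge0$ exceeds $22$. For $d\ge9$, let $q_3=\varphi^3$ and $q_6=\varphi^6$.

In both cases, $\Omega^nq_n$ is the Fourier transform of a function that dominates $b_n$. Set
$$Q_m=\int q_6\mathsf C^m,\qquad Y=\int q_3^2(0.68+0.5\varphi)\mathsf C^3,\qquad Z=\int|\nabla q_3|^2\mathsf C^2.$$

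**Proposition 3.1.** *For all $d\ge8$,*
$$H_{0,2}\le1.29,\quad H_{2,2}\le0.1319,\quad H_{4,2}\le0.0371,\quad H_{2,3}\le0.3357,\quad H_{4,3}\le0.1507.$$
*Moreover the following upper bounds hold.*

| | $Q_1$ | $Q_2$ | $Q_3$ | $Y$ | $Z$ |
|---|---|---|---|---|---|
| $d=8$ | 0.00217 | 0.00766 | 0.05545 | 0.068 | 0.0133 |
| $d\ge9$ | 0.00347 | 0.00907 | 0.0391 | 0.0416 | 0.0156 |

Let $\Psi$ be the set of Fourier transforms of symmetric probability measures on $\mathbb Z^d\setminus\{0\}$.

**Proposition 3.2.** *For $d\ge8$ and $\psi\in\Psi$, we have $\int\psi^2\le1/16$, and $\int\psi^2\mathsf C^m\le H_{2,m}$ for $m=2,3$.*

### 3.1 Return probabilities

Let $u_n(j)$ be the probability that simple random walk is at $e_1+\dots+e_j$ at time $n$. Let $u_n=u_n(0)=\int\varphi^n$, which vanishes for odd $n$. By Jensen's inequality, $u_n$ is nonincreasing in $d$. Direct counting gives
$$u_2=\frac1\Omega,\qquad u_4=\frac{3(\Omega-1)}{\Omega^3},\qquad u_6=\frac{15\Omega^2-45\Omega+40}{\Omega^5}.\tag{3.1}$$

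Let $\mathsf p_n$ be the law of the walk at time $n$. Exchangeability of the steps gives
$$x_1\mathsf p_n(x)=\frac n\Omega\big(\mathsf p_{n-1}(x-e_1)-\mathsf p_{n-1}(x+e_1)\big).$$
We use this to eliminate from the one-step equation the points with a coordinate equal to $2$. This yields
$$u_n(j)=\frac n{n+j}\cdot\frac{j\,u_{n-1}(j-1)+(d-j)\,u_{n-1}(j+1)}d,\qquad u_0(j)=\mathbf 1_{j=0}.\tag{3.2}$$

**Lemma 3.3.** *Let $d\le9$, and let $n_0\ge20$ be even. Suppose that $u_{n_0}(j)\le u_{n_0}e^{-dj/(2n_0+4)}$ for all $j$. Then $u_n\le u_{n_0}\big(\frac{n_0+2}{n+2}\big)^{d/2}$ for all $n\ge n_0$.*

*Proof.* Let $\rho_n=e^{-d/(2n+4)}$, and suppose that $u_{n-1}(j)\le f\rho_{n-1}^j$ for all $j$. By (3.2),
$$u_n(j)\le f\rho_{n-1}^{j+1}\,\frac{1+jv}{1+j/n},\qquad\text{where }v=\frac{e^{d/(n+1)}-1}d.$$
For $t=n+1\ge22$ we have $v\le\frac1t+\frac d{2t^2}+\frac{1.12d^2}{6t^3}$. Hence
$$v-\frac1n-\frac d{2t(t+1)}\le\frac1{t^2}\Big(-1+\frac{20}t\Big)<0.$$
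Since $\frac d{2t(t+1)}=\log(\rho_n/\rho_{n-1})$, it follows that $u_n(j)\le f\rho_{n-1}\rho_n^j$. As $\rho_{n-1}\le(\frac{n+1}{n+2})^{d/2}$, induction concludes. ∎

Recursion (3.2) gives the following values of $10^6u_n$, accurate to one unit in the last digit.

| $n$ | 8 | 10 | 12 | 14 | 16 | 18 | 20 |
|---|---|---|---|---|---|---|---|
| $d=8$ | 1082.6 | 467.51 | 230.72 | 125.89 | 74.228 | 46.525 | 30.626 |
| $d=9$ | 707.12 | 279.87 | 127.56 | 64.747 | 35.756 | 21.120 | 13.174 |

| $n$ | 22 | 24 | 26 | 28 | 30 | 32 | 34 | 36 | 38 | 40 |
|---|---|---|---|---|---|---|---|---|---|---|
| $d=8$ | 20.983 | 14.860 | 10.820 | 8.067 | 6.138 | 4.753 | 3.739 | 2.981 | 2.406 | 1.964 |

At the final times, the values of $10^6u_{n_0}(j)$ for $j=0,2,4,6,8$ are:

- for $d=8$ and $n_0=40$: $1.964,\ 1.614,\ 1.326,\ 1.087,\ 0.891$;
- for $d=9$ and $n_0=20$: $13.174,\ 8.483,\ 5.394,\ 3.383,\ 2.088$.

Successive ratios are below $e^{-8/42}>0.826$ and $e^{-9/22}>0.664$ respectively, so Lemma 3.3 applies. It gives $u_n\le6.12(n+2)^{-4}$ for $d=8$ and $n\ge40$. It gives $u_n\le14.48(n+2)^{-9/2}$ for $d=9$ and $n\ge20$.

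### 3.2 Proof of Propositions 3.1 and 3.2

*Proof of Proposition 3.1.* Let $h_m=H_{8,m}=\sum_{n\ge8}\binom{n+m-9}{m-1}u_n$. We use the tables for $n\le n_0$. For even $n>n_0$, the bounds from Lemma 3.3 give decreasing summands. So we bound that part by half the corresponding integral over $[n_0,\infty)$. The results, written as tabulated part plus tail, are:

| | $h_1$ | $h_2$ | $h_3$ |
|---|---|---|---|
| $d=8$ | $0.002135+0.000014\le0.00215$ | $0.007628+0.000744\le0.00838$ | $0.03703+0.02956\le0.0666$ |
| $d=9$ | $0.001250+0.000042\le0.0013$ | $0.003364+0.000903\le0.0043$ | $0.01032+0.01404\le0.0244$ |

The identity $\mathsf C=1+\varphi\mathsf C$ gives, for $j\le7$,
$$H_{j,m}=\sum_{j\le n<8}\binom{n-j+m-1}{m-1}u_n+\sum_{i=0}^{m-1}\binom{7-j+i}ih_{m-i}.$$
Thus $H_{j,m}$, $Q_m$ and $Y$ are affine functions of $h_1,h_2,h_3$. In each of them the coefficients of the $h_i$ are nonnegative. We may therefore substitute the upper bounds above, together with (3.1).

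For $d=8$, this substitution gives the following values in place of $H_{j,m}$.

| | $j=0$ | $j=2$ | $j=4$ | $j=6$ |
|---|---|---|---|---|
| $m=1$ | 1.078650 | 0.078650 | 0.016150 | 0.005164 |
| $m=2$ | 1.289107 | 0.131807 | 0.037007 | 0.015694 |
| $m=3$ | 1.835216 | 0.335652 | 0.150688 | 0.092824 |

The bounds on $Q_m$ and on $Y=\int q_3^2(1.18\,\mathsf C^3-0.5\,\mathsf C^2)$ follow. For $d\ge9$ we have $Q_m=H_{6,m}$ and $Y=0.68H_{6,3}+0.5H_{7,3}$. All the $H_{j,m}$ are nonincreasing in $d$, so the values for $d=9$ suffice.

For $Z$, integration by parts and $\Delta\varphi=-\varphi$ give $\int\varphi^n|\nabla\varphi|^2=u_{n+2}/(n+1)$. If $q_3=\varphi^3-\beta\varphi$, then
$$Z=\sum_{n\ge0}\frac{9(n-3)_+-6\beta(n-1)_++\beta^2(n+1)}{n+1}\,u_{n+2}.$$
For $d=8$, the terms with $n\le8$ sum to less than $0.00829$. The others sum to at most $8.29(h_1-u_8-u_{10})<0.00498$. For $d\ge9$ we have $\beta=0$, and $Z\le1.8u_6+9h_1\le0.0156$. ∎

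*Proof of Proposition 3.2.* By convexity we may take $\psi=\hat\sigma_a$. The first bound holds because the orbit of $a$ has at least $\Omega$ points.

For the second, let $f$ be the inverse Fourier transform of $\mathsf C^m$. It is a mixture over $t$ of product laws, whose factors are laws of differences of two i.i.d. Poisson variables. These factors are symmetric and log-concave. So $f$ is nonincreasing in each $|x_i|$, and $f(2e_1)\le f_2:=f(e_1+e_2)$. Hence $f(x)\le f_2$ for all $x\ne0$ with even coordinate sum.

Now $\int\hat\sigma_a^2\mathsf C^m$ is the average of $f(a-a')$ over $a'$ in the orbit of $a$. In particular
$$H_{2,m}=\frac{f(0)+f(2e_1)+(\Omega-2)f_2}\Omega.$$
If $a$ lies on an axis, the claim follows term by term. Otherwise its orbit has at least $7\Omega$ points, and the average is at most $f(0)/(7\Omega)+f_2$. This is at most $H_{2,m}$, because $f(0)\ge1$ and $f_2\le\frac87H_{2,m}<\frac37$. ∎

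## 4 Bounding the diagrams, and the infrared bound

From now on $d\ge8$. Let $G\ge0$ be symmetric with $\sum_x\langle x\rangle^2G(x)<\infty$. We call $G$ *admissible* at $p$ if
$$1/\hat G=F:=1-\alpha\varphi+\hat\Pi_{\rm odd}-\hat\Pi_{\rm even}$$
for some symmetric summable $\Pi_{\rm odd},\Pi_{\rm even}\ge0$ with second moments at most $\alpha/6$ and $0.18\alpha$ respectively.

**Theorem 4.1.** *If $0.99\le\alpha\le1.105$ and $G$ is admissible, then*
$$r\le0.328,\qquad W_{\rm odd}\le0.156\,\alpha,\qquad W_{\rm even}\le0.175\,\alpha,\qquad\frac\Omega{\Omega-1}(1+\Lambda)\le1.103.$$

In Sections 4.1 and 4.2 we work under these assumptions. Let $\Gamma=6/5$ and $\lambda=\alpha/1.105\le1$.

### 4.1 Fourier estimates

Let $\Pi\ge0$ be symmetric with second moment $M$. Then $\hat\Pi(k)=\sum_x\Pi(x)\prod_i\cos(k_ix_i)$. The inequalities $1-\cos nt\le n^2(1-\cos t)$ and $|\sin nt|\le|n||\sin t|$ give
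$$0\le\hat\Pi(0)-\hat\Pi\le M(1-\varphi),\qquad|\nabla\hat\Pi|\le M|\nabla\varphi|.$$
Since $F(0)>0$, we get
$$0<\hat G\le\frac\Gamma\alpha\,\mathsf C.\tag{4.1}$$
We also have $|\nabla\varphi|^2\le(1-\varphi^2)/8$, by the Cauchy–Schwarz inequality. As $\Gamma(1+\frac16+0.18)^2/8<0.273$, it follows that
$$0\le\hat G\,|\nabla F|^2\le0.273\,\alpha(1+\varphi).\tag{4.2}$$
Finally, for some $\psi_0\in\Psi$ and some $0\le c_0\le0.18$,
$$\Delta F=\alpha(\varphi+c_0\psi_0)-\widehat{|x|^2\Pi_{\rm odd}}.\tag{4.3}$$

**Lemma 4.2.** *There is a function $\mathsf m$ with $|\mathsf m|\le1$ and $\mathsf m^2\mathsf C^3\le\varphi^2\mathsf C^3+0.085$ such that, for every symmetric summable $u\ge0$,*
$$\sum_yu(y)W[G](y)\le\frac{\Gamma^3}{2\alpha^2}\int|\hat u|\,\big(|\mathsf m|+0.18|\psi_0|\big)\mathsf C^3.$$

*Proof.* Expanding $|x+x'|^2$ gives, for symmetric $f$,
$$\widehat{W[f]}=\tfrac12\big(|\nabla\hat f|^2-\hat f\Delta\hat f\big).\tag{4.4}$$
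Thus $\widehat{W[G]}=\frac12\hat G^3(\Delta F-\hat G|\nabla F|^2)$. The last term of (4.3) contributes $-\frac12(|x|^2\Pi_{\rm odd})*G^{*3}\le0$ to $W[G]$, so we drop it. With $\mathsf m=\varphi-\hat G|\nabla F|^2/\alpha$, the inequality follows from (4.1).

By (4.2), $\mathsf m\in[\varphi-0.273(1+\varphi),\varphi]\subset[-1,1]$. So $\mathsf m^2-\varphi^2$ is at most the positive part of $0.273(1+\varphi)(0.273-1.727\varphi)$. For $|t|\le1$,
$$0.085(1-t)^3-0.273(1+t)(0.273-1.727t)\ge0.010471+0.141942\,t+0.641471\,t^2>0.$$
This gives the bound on $\mathsf m^2\mathsf C^3$. ∎

**Lemma 4.3.** *We have $W_{\rm l}\le0.309\lambda^{-2}$, $W_{\rm m}\le0.24\lambda^{-2}$, $W_{\rm f}\le0.1555$ and $B\le0.172\lambda^{-1}$.*

*Proof.* We use Propositions 3.1 and 3.2 and the Cauchy–Schwarz inequality throughout. Let $J=0.3357$. For $\psi,\psi'\in\Psi$ we have $|\psi|\le1$, and
$$\int|\psi\psi'|\mathsf C^3\le J,\qquad\int|\psi|\varphi^2\mathsf C^3\le\sqrt{JH_{4,3}}\le0.225.$$
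Note that $\Gamma^3/(2\alpha^2)\le0.7077\lambda^{-2}$. Lemma 4.2 with $u=\sigma_a$ gives
$$W_{\rm l}\le0.7077\lambda^{-2}\big(\sqrt{J(J+0.085)}+0.18J\big)\le0.309\lambda^{-2}.$$
Next, $\int\hat\sigma_b^2\,\mathsf m^2\mathsf C^3\le0.225+0.085/16$. So Lemma 4.2 with $u=\sigma_a*\sigma_b$ gives
$$W_{\rm m}\le0.7077\lambda^{-2}\big(\sqrt{J(0.225+0.085/16)}+0.18J\big)\le0.24\lambda^{-2}.$$

By (4.4),
$$\widehat{W[g]}=\alpha^2\Big(\varphi^2\,\widehat{W[G]}+\tfrac12\hat G^2\big(\varphi^2+|\nabla\varphi|^2\big)\Big).$$
We apply Lemma 4.2 to the first term with $\hat u=\hat\sigma_a\varphi^2$. In the second term we use $\varphi^2+|\nabla\varphi|^2\le\frac78\varphi^2+\frac18$. Then
$$2W_{\rm f}\le\frac{\Gamma^3}2\cdot1.18\cdot0.225+\frac{\Gamma^2}2\sqrt{H_{2,2}}\Big(\tfrac78\sqrt{H_{4,2}}+\tfrac18\sqrt{H_{0,2}}\Big)\le0.2294+0.0812.$$
Lastly, $B\le\frac{\Gamma^2}\alpha\max_{a\ne0}\int|\hat\sigma_a\varphi|\mathsf C^2\le\frac{\Gamma^2}\alpha H_{2,2}$. ∎

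**Lemma 4.4.** *The sum $\frac12\sum_x|x|^2(p^3b_3*G)(x)^2$ is at most $0.0651\lambda^4$ if $d=8$, and at most $0.0514\lambda^4$ if $d\ge9$.*

*Proof.* Write $q=q_3$. By Parseval's identity the sum is at most $\frac12\alpha^6I$, where $I=\int|\nabla(q\hat G)|^2=I_1+2I_2+I_3$ and
$$I_1=\int q^2|\nabla\hat G|^2,\qquad I_2=\int q\hat G\,\nabla q\cdot\nabla\hat G,\qquad I_3=\int\hat G^2|\nabla q|^2.$$
Let $I_0=\int q^2\hat G^3\Delta F$. Integrating the divergence of $q^2\hat G^3\nabla F$ gives $3I_1+2I_2=I_0$. Together with $I_2^2\le I_1I_3$, this implies $3I_2\le\sqrt{I_3^2+3I_0I_3}-I_3$. Therefore
$$I=\tfrac13I_0+\tfrac43I_2+I_3\le\tfrac19\big(2\sqrt{I_3}+\sqrt{I_3+3I_0}\big)^2.$$

By (4.1), $I_3\le\Gamma^2Z/\alpha^2$. Since $q^2\hat G^3$ is the transform of a nonnegative function, we may drop the last term of (4.3) in $I_0$. Using $\varphi+c_0\psi_0\le0.68+0.5\varphi$, we get $I_0\le\Gamma^3Y/\alpha^2$. So the sum is at most
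$$\frac{\alpha^4}{18}\Big(2\Gamma\sqrt Z+\sqrt{\Gamma^2Z+3\Gamma^3Y}\Big)^2,$$
and Proposition 3.1 concludes. ∎

### 4.2 Proof of Theorem 4.1

Since $q_6\ge0$, (4.1) gives $X_m\le\int\alpha^6q_6\hat G^m\le\alpha^{6-m}\Gamma^mQ_m$.

By (2.5), the sum defining $S$ is at most $6p^2+10(12d-20)p^4$ when $\|a\|_1\in\{2,4\}$. When $\|a\|_1\in\{3,5\}$ it is at most $36p^3+1800dp^5$, using $b_5(a)\le120d$.

These expressions, as well as $\Omega p^2$ and $\ell$, decrease with $d$ at fixed $\alpha$. They are also of degree at least two in $\alpha$. With (2.1), (2.2) and Lemma 4.4, each quantity below is thus at most $\lambda^2$ times the displayed value.

| | $\Omega p^2$ | $\ell$ | $S$ | $X_1$ | $X_2$ | $X_3$ |
|---|---|---|---|---|---|---|
| $d=8$ | 0.0764 | 0.0051 | 0.046 | 0.0043 | 0.0165 | 0.1293 |
| $d\ge9$ | 0.0679 | 0.0041 | 0.0352 | 0.0069 | 0.0195 | 0.0912 |

| | $T_{\rm f}$ | $T_{\rm l}$ | $S+15X_1+5X_2+X_3$ | $\Lambda$ | $W_1$ |
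|---|---|---|---|---|---|
| $d=8$ | 0.2354 | 0.3453 | 0.3223 | 0.0339 | 0.0892 |
| $d\ge9$ | 0.2290 | 0.3307 | 0.3274 | 0.0407 | 0.0815 |

Both $\frac{16}{15}\cdot1.0339$ and $\frac{18}{17}\cdot1.0407$ are less than $1.103$, which proves the last claim. In all dimensions $d\ge8$ we have
$$T_{\rm f}\le0.236\lambda^2,\qquad T_{\rm l}\le0.346\lambda^2,\qquad W_1\le0.09\lambda^2,\qquad r\le0.328.$$
Lemma 4.3 then gives $U\le0.076\lambda+0.073$ and $V\le0.0196\lambda^2$. By (2.3), and since $r\le0.328\lambda$,
$$W_{\rm odd}\le\lambda\,(0.09+0.368\cdot0.149+1.391\cdot0.0196)\le0.156\,\alpha.$$
Since $\alpha\ge0.99$, we also get
$$W_{\rm even}\le1.121\,(0.076\lambda+0.073)+0.824\cdot0.0196\,\lambda\le0.175\,\alpha.\qquad∎$$

### 4.3 Proof of Theorem 1.2

Let $p_0=0.99/\Omega<p_c$. Let $\mathcal I$ be the set of $p\in[p_0,p_c)$ for which, with $G=\tau_p$,
$$\alpha\le1.105,\qquad r\le\tfrac12,\qquad W_{\rm odd}\le\alpha/6,\qquad W_{\rm even}\le0.18\,\alpha.$$
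By exponential decay, $p\mapsto\tau_p$ is continuous on $[0,p_c)$ for the norm $\sum_x\langle x\rangle^2|G(x)|$. Hence the diagrams (2.1) and (2.2) are continuous in $p$, and $\mathcal I$ is relatively closed.

We have $\tau_{p_0}\le G_0:=\sum_{n\ge0}(p_0D)^{*n}$. The function $G_0$ is admissible with $\Pi_{\rm odd}=\Pi_{\rm even}=0$. By Theorem 4.1 and monotonicity in $G$, we get $p_0\in\mathcal I$.

If $p\in\mathcal I$, then $\tau_p$ is admissible by Theorem 2.1. Theorems 4.1 and 2.2 then show that all four inequalities are strict. So $\mathcal I$ is also relatively open, and $\mathcal I=[p_0,p_c)$.

The infrared bound is (4.1). It gives $\tau_p^{*3}(0)\le(\Gamma/0.99)^3H_{0,3}$. The triangle condition follows because $\tau_p\uparrow\tau_{p_c}$ as $p\uparrow p_c$. ∎

## 5 Asymptotics of the critical two-point function

In this section $p\in[p_0,p_c)$ and $\tau=\tau_p$. Constants may depend on $d$ and on the exponents, but not on $p$. Let $\Pi=\Pi_{\rm odd}+\Pi_{\rm even}$, whose mass and second moment are bounded. We call $\theta\ge0$ *good* if $\tau(x)\le C\langle x\rangle^{-\theta}$ for all $x$ and $p$.

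### 5.1 Decay of the coefficients

**Lemma 5.1.** *If $\theta$ is good and $\varepsilon>0$, then $\Pi(x)\le C\langle x\rangle^{-2\theta+\varepsilon}$.*

*Proof.* We may assume that $0<\varepsilon<\theta$ and $|x|\ge2$. Use the ladders of Section 2.4, now discarding all avoidance constraints. Relabel the two sides of the ladder as $x_0=0,x_1,\dots,x_N=x$ and $y_0=w_0,y_1,\dots,y_N=x$. Then
$$\Pi_N(x)\le\sum pD(y_0)\prod_{j=1}^N\tau(x_j-x_{j-1})\tau(y_j-y_{j-1})\prod_{j=1}^{N-1}(\tau-\delta)(x_j-y_j).$$
Summing over two rails and one adjacent rung, with the other rung fixed and nonzero, costs at most
$$\max_{a\ne0}\,g*\tau*\tau(a)\le\Gamma^3H_{2,3}/\alpha^2<\bar r:=0.6.$$

Let $i$ and $j$ index a longest rail on the first and second side. By symmetry we may assume that $i\le j$. Both rails have length at least $|x|/(2N)$. Let $s$ be the power of two such that the longer of them has length in $(s/2,s]$. Then every line of the ladder has length at most $3Ns$.

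Bound the two chosen rails by $Cs^{-\theta}(|x|/N)^{-\theta}$ and remove them. The part to the left of cell $i$ is rooted at $0$, and has total weight at most $C\bar r^{\,i}$. The part to the right of cell $j$ is rooted at $x$, and has total weight at most $C\bar r^{\,N-j}$. If $i=j$, nothing else remains.

If $i<j$, the remaining lines give $\tau*M*\tau(x_j-y_{i-1})$. Here $M$ is the weight of the ladder from rung $i$ to rung $j-1$, as a function of $x_{j-1}-y_i$. When $j=i+1$ this is at most $\|\tau^{*3}\|_\infty\le C$. Otherwise it is at most
$$\|\tau^{*2}\|_\infty\|M\|_1\le C\,\bar r^{\,j-i}\sum_{|y|\le4Ns}\tau^{*2}(y)^2.$$
By Theorem 1.2 and the Hausdorff–Young inequality, $\tau^{*2}$ is bounded in $\ell^q$ for each $q>2$, since $d\ge8$. By Hölder's inequality the last sum is at most $C(Ns)^\varepsilon$.

Summing over $i$, $j$ and $s\ge|x|/(2N)$ gives $\Pi_N(x)\le CN^C\bar r^{\,N}|x|^{-2\theta+\varepsilon}$. It remains to sum over $N$. ∎

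### 5.2 Proof of Theorem 1.1

**Lemma 5.2.** *If $\theta$ is good, then so is every $\theta'\ge0$ with $\theta'<\min(\theta+1,\,2+d/2)$.*

*Proof.* Fix a small $\varepsilon>0$, and let $R=|x|^{1-\varepsilon}$ with $x\ne0$. In each of $\Pi_{\rm odd}$ and $\Pi_{\rm even}$, remove the mass outside $\{|y|\le R\}$ and spread it uniformly on this ball. The mass moved is at most $CR^{-2}$, and the second moments do not increase.

Let $F_R$ be the corresponding modification of $F=1/\hat\tau$. As for (4.1), we have $F_R\ge c|k|^2$. Also $|\partial_iF_R|\le C|k|$, and $|\partial_i^nF_R|\le C_nR^{n-2}$ for $n\ge2$.

Let $G_R$ be the inverse transform of $1/F_R$. Split $1/F_R$ with a smooth cutoff at scale $|k|=1/R$. The low frequencies contribute at most $CR^{2-d}$ to $G_R(x)$. The $n$-th derivatives of the remaining part are bounded by $C_nR^{n+2}$, so it contributes at most $C_nR^2(R/|x|)^n$. Taking $n$ large gives $|G_R(x)|\le CR^{2-d}$.

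Let $1<q<2$, and let $q'$ be its conjugate exponent. Then $|k|^{-4}\in L^q$. By the Hölder and Hausdorff–Young inequalities,
$$|\tau(x)-G_R(x)|\le C\int\frac{|F-F_R|}{|k|^4}\le C\|F-F_R\|_{L^{q'}}\le C\|\Pi\mathbf 1_{|y|>R}\|_{\ell^q}+CR^{-2-d/q'}.$$
By Lemma 5.1 and interpolation, the $\ell^q$ norm is at most $CR^{-2/q-(2\theta-\varepsilon)/q'}$.

As $q\uparrow2$ and $\varepsilon\downarrow0$, the two decay exponents tend to $\theta+1$ and $2+d/2$. Since $d-2\ge2+d/2$, the result follows. ∎

We conclude with the following result of Hara [12, Theorem 1.4].

> Let $d\ge3$, and let $\mathcal J:\mathbb Z^d\to\mathbb R$ be symmetric. Assume that $\hat{\mathcal J}(0)=1$, that $1-\hat{\mathcal J}(k)\ge c|k|^2$ on $[-\pi,\pi]^d$, that $\sum_x|x|^2|\mathcal J(x)|<\infty$, and that $|\mathcal J(x)|\le C\langle x\rangle^{-d-2}$. Then $\int e^{ik\cdot x}(1-\hat{\mathcal J}(k))^{-1}\sim A|x|^{2-d}$ as $x\to\infty$, for some $A>0$.

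*Proof of Theorem 1.1.* The exponent $0$ is good. By Lemma 5.2, every $\theta<2+d/2$ is good. Lemma 5.1 then gives $\Pi(x)\le C\langle x\rangle^{-d-3}$, uniformly in $p$.

Take a sequence $p\uparrow p_c$ along which $pD-\Pi_{\rm odd}+\Pi_{\rm even}$ converges pointwise to some $\mathcal J$. By dominated convergence, $F\to1-\hat{\mathcal J}$. Since $F(0)=1/\chi(p)\to0$, we have $\hat{\mathcal J}(0)=1$. Theorem 1.2 gives $1-\hat{\mathcal J}(k)\ge c|k|^2$, and also justifies passing to the limit in the inversion formula:
$$\tau_{p_c}(x)=\int\frac{e^{ik\cdot x}}{1-\hat{\mathcal J}(k)}.$$
Hara's theorem applies to $\mathcal J$ and yields (A). ∎
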